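\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SB}{\mathcal{S}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ot}{\otimes}
\newcommand{\La}{\Lambda}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
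\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Fund}{Fund}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
Consider singular Soergel bimodules for Elias's $q$-deformed Cartan matrix in affine type $A$. We show that the monoidal category attached to each two-sided cell is equivalent, in degree zero, to tilting modules for a product of quantum general linear groups. This product quantizes the reductive centralizer of the corresponding nilpotent matrix. The equivalence holds over $\Z[q,q^{-1}]$, so it specializes to every root of unity and every characteristic. The lowest cell gives the integral quantum Satake equivalence for $\gl_n$.
\end{abstract}

\title{Quantum Satake for every cell in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{One equivalence for each cell}

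Geometric Satake belongs to a family of equivalences indexed by nilpotent orbits. Lusztig \cite{LusIV,LusTensor} matched the two-sided cells of an affine Weyl group with nilpotent orbits for the dual group, and attached a monoidal category to each cell. He conjectured that this category is controlled by the reductive centralizer of the nilpotent element. The lowest cell corresponds to the zero orbit, and there the conjecture is geometric Satake. In type $A$, Xi \cite{Xi} proved the conjecture on Grothendieck rings. Categorical versions in characteristic zero are due to Bezrukavnikov \cite{Bez} and Bezrukavnikov--Ostrik \cite{BO}.

Elias \cite{EQS} restated geometric Satake in terms of singular Soergel bimodules, and discovered that in type $A$ it can be deformed. His \emph{exotic} affine Cartan matrix has a parameter $q$, which turns $\mathfrak{sl}_n$ into $U_q(\mathfrak{sl}_n)$. He proved this for $n=2,3$. Elias and Thomas \cite{ET} recently proved it for all $n$, in characteristic zero and away from roots of unity, and left the integral statement open. Both papers concern the lowest cell.

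We prove that the exotic Cartan matrix quantizes the whole family, and that it does so integrally.

Let $\A=\Z[q,q^{-1}]$, $K=\Q(q)$ and $z=q^2$. The extended affine symmetric group $S_n\ltimes\Z^n$ acts on $R=\A[x_1,\dots,x_n]$ by permuting the variables and multiplying them by powers of $z$. The simple roots are $x_j-x_{j+1}$ for $0\le j<n$, where $x_0=zx_n$. Up to rescaling the roots, the Cartan matrix is the exotic one.

Fix a partition $\mu$ of $n$. Take the singular Soergel bimodules over the invariant ring $R^{S_\mu}$, and set to zero those lying in cells strictly below the cell of the longest element of $S_\mu$. The result is a graded monoidal category $\J_\mu$ over $\A$ (Definition \ref{def:J}). It is the singular form of Lusztig's category for this cell. On the other side, put
\[ m_i=\mu_i-\mu_{i+1},\qquad G_\mu=\prod_i GL_{m_i}. \]
This is the reductive centralizer of a nilpotent matrix with $m_i$ Jordan blocks of size $i$. Consider modules for Lusztig's $\A$-form of $\bigotimes_i U_q(\gl_{m_i})$. Let $\Tilt_q(G_\mu)$ be the category generated, under tensor products, direct sums and summands, by the quantum exterior powers of the vector representations and the inverse determinants.

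Following \cite{EQS}, a functor $\Phi$ to a graded category is a \emph{degree-zero equivalence} if three conditions hold: it is bijective onto morphisms of degree zero, there are no morphisms of negative degree between objects in its image, and every object is a direct sum of shifts of objects in its image.

\begin{thm}\label{thm:main}
For every $n$ and every partition $\mu$ of $n$, there is an $\A$-linear monoidal degree-zero equivalence
\[ \Phi\colon \Tilt_q(G_\mu)\longrightarrow \J_\mu . \]
\end{thm}

When $\mu=(n)$ nothing is set to zero, and Theorem \ref{thm:main} is the quantum Satake equivalence for $\gl_n$ over $\Z[q,q^{-1}]$.

\begin{example}
Let $\mu=(2,2)$, so that $G_\mu=GL_2$. The vector representation goes to the ring $R$, viewed as a bimodule over $R^{\langle s_0,s_2\rangle}$ and $R^{\langle s_1,s_3\rangle}$. These two rings are identified by rotating the Dynkin diagram. Up to sign, the corresponding circle evaluates to
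\[ \partial_1\partial_3\big((zx_4-x_1)(x_2-x_3)\big)=1+z=q[2]. \]
\end{example}

\subsection{Specializing $q$}

Let $\Bbbk$ be a field with a chosen $q\in\Bbbk^\times$. Apply $\ot_\A\Bbbk$ to the morphism spaces of $\J_\mu$ and take the Karoubi envelope, to get $\J_{\mu,\Bbbk}$. As with the diagrammatic categories of \cite{EQS}, this ignores the extra bimodule maps which appear when the realization is not faithful. Morphisms between tilting modules commute with base change, so Theorem \ref{thm:main} gives the following.

\begin{cor}
For every $\Bbbk$ and $q$, there is a monoidal degree-zero equivalence from tilting modules for $\bigotimes_i U_q(\gl_{m_i})$ over $\Bbbk$ to $\J_{\mu,\Bbbk}$. In particular, the indecomposable objects of $\J_{\mu,\Bbbk}$ are indexed up to shift by the dominant weights of $G_\mu$, and their products decompose like tensor products of tilting modules.
\end{cor}

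\begin{remark}
We reach the cells through quiver Hecke algebras of the cyclic quiver. Their action on bimodules is that of Khovanov--Lauda \cite{KL}; Mackaay--Thiel \cite{MT} gave an affine version for the usual realization. Our numerical input is the description of the affine canonical basis by Beck--Chari--Pressley \cite{BCP} and Beck--Nakajima \cite{BN}. The cells of quantum affine $\mathfrak{sl}_\ell$ were determined by McGerty \cite{McGcells} and in \cite{BN}.

Kleshchev--Muth \cite{KM} found symmetric group actions on imaginary modules for quiver Hecke algebras. Murata \cite{Mur} showed that, for general parameters on the cyclic quiver, these become Iwahori--Hecke algebra actions. Claim \ref{cl:hecke} below is the bimodule counterpart of Murata's action, which we derive by a trace argument in the style of Kazhdan--Wenzl \cite{KW}. What is new here is the monoidal equivalence for Soergel bimodules, in all cells and over $\A$.
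\end{remark}

\begin{remark}
We do not describe the morphisms of positive degree. We also work with bimodules throughout, so we do not address the conjecture of \cite{ET} comparing double ladders with double leaves.
\end{remark}

\subsection{Organization of the paper}

In \S\ref{sec:bim} we define the bimodules and the category $\J_\mu$. In \S\ref{sec:comp} we make the only two computations needed, the bigon and the circle. In \S\ref{sec:generic} we construct $\Phi$ on polynomial representations over $K$. In \S\ref{sec:integral} we show that it matches the integral forms, and finish the proof. The appendix verifies Soergel's conjecture for the exotic realization over $K$.

\section{Singular Soergel bimodules}\label{sec:bim}

\subsection{Polynomials and invariants}

Variables have degree $2$. An \emph{alphabet} is a finite set of variables, and $\Res(A,B)=\prod_{a\in A,\,b\in B}(a-b)$.

Fix $\ell\ge3$, and call the elements of $\Z/\ell=\{1,\dots,\ell\}$ \emph{colors}. A composition $\nu\in\Z_{\ge0}^\ell$ of $n$ cuts $x_1,\dots,x_n$ into consecutive blocks $X_1,\dots,X_\ell$, which may be empty. Let $R_\nu\subset R$ be the ring of polynomials symmetric in each block. Put $t_a=1$ for $a\ne\ell$, and $t_\ell=z$.

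The bimodule $F_a^{(k)}$ moves $k$ variables from block $a$ to block $a+1$. To define it, split $X_a=Y\sqcup U$ with $|U|=k$, and take the ring of polynomials symmetric in $Y$, in $U$, and in each other block. The ring $R_\nu$ acts on the right by inclusion. For the new composition $\nu'$, the ring $R_{\nu'}$ acts on the left, using $Y$ as block $a$ and $t_aU\sqcup X_{a+1}$ as block $a+1$. We place $1$ in degree $-k\nu_{a+1}$. If $k>\nu_a$, the bimodule is zero. Exchanging the two actions gives the bimodule $E_a^{(k)}$, which is biadjoint to $F_a^{(k)}$ up to shift.

Let $\SB$ be the $2$-category whose objects are the compositions $\nu$, whose $1$-morphisms are sums of shifts of products of these bimodules, and whose $2$-morphisms are bimodule maps. When $\ell\ge n+2$, empty blocks allow us to split, merge and rotate blocks freely, so $\SB$ contains all singular Bott--Samelson bimodules. Theorem \ref{thm:main} refers to this case. We allow any $\ell\ge3$ until \S\ref{sub:end}.

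An \emph{$F$-word} is a product of bimodules $F_a^{(k)}$. We list the colors of a word in the order they are applied, so the first color belongs to the rightmost tensor factor.

\begin{prop}\label{prop:soergel}
Over $K$, each $1$-morphism is a direct sum of shifts of indecomposable bimodules $B_p$, indexed by double cosets. Their characters are Kazhdan--Lusztig basis elements of the affine Schur algebra. There are no maps $B_p\to B_{p'}$ of negative degree, and $\Hom^0(B_p,B_{p'})=\delta_{pp'}K$.
\end{prop}

The proof is in the appendix.

\subsection{The cell quotient}

Let $\mu$ be a partition of $n$, padded with zeros to have $\ell$ parts. Call a composition \emph{bad} if its decreasing rearrangement is not $\le\mu$ in the dominance order.

\begin{defn}\label{def:J}
Let $\I$ be the ideal of those $2$-morphisms of $\SB$ which, over $K$, factor through a sum of $1$-morphisms each passing through a bad object. Let $\J=\J_\mu$ be the Karoubi envelope of $\End_{\SB}(\mu)/\I$, and let $\J_K$ be the Karoubi envelope of its extension to $K$.
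\end{defn}

In each degree, the morphism spaces of $\J$ are finitely generated torsion-free $\A$-modules.

By Shi and Lusztig \cite{Shi,LusA,ShiOrder}, two-sided cells of the affine symmetric group are indexed by partitions. The longest element of $S_\nu$ lies in the cell of the rearrangement of $\nu$, and lower cells correspond to larger partitions in the dominance order. It follows that the identity of the unit object is not in $\I$. It also follows, for $\ell\ge n+2$, that $B_p$ survives in $\J_K$ exactly when the longest element of $p$ lies in the cell of $\mu$. We call the surviving $B_p$ the \emph{simple} objects of $\J_K$.

Here is a convenient test for badness. Choose real numbers $\xi_1>\dots>\xi_\ell$, linearly independent over $\Q$. Give $F_a^{(k)}$ the weight $k\alpha_a$ in the free abelian group on $\alpha_1,\dots,\alpha_\ell$, and let $\delta=\sum_a\alpha_a$. Define a linear form by $h(\alpha_a)=\xi_a-\xi_{a+1}$. Its kernel is $\Z\delta$. A composition $\nu$ which is not bad satisfies $\sum\nu_a\xi_a\le\sum\mu_a\xi_a$. Therefore
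\begin{equation}\label{eq:bad}
\text{an $F$-word with an initial segment of weight $\beta$, $h(\beta)<0$, is zero in $\J$.}
\end{equation}

\subsection{The quiver Hecke algebra}\label{sub:klr}

An $F$-word starting at $\nu$, with all exponents equal to $1$, is a quotient of $R_\nu[u_1,\dots,u_d]$. Here $u_r$ is the variable moved at step $r$. A \emph{dot} is multiplication by some $u_r$. The \emph{crossing} of two consecutive steps is defined as follows, with each variable staying attached to its color when the colors differ.
\begin{itemize}
\item For equal colors, it is the divided difference in the two variables.
\item From $(a+1,a)$ to $(a,a+1)$, it is multiplication by $t_au-u'$. Here $u$ has color $a$ and $u'$ has color $a+1$.
\item In all other cases it is induced by the identity.
\end{itemize}

These formulas descend to the quotients. For equal colors, the relations are generated by polynomials symmetric in the two variables. For adjacent colors, write $P(u')=\Res(u',X_{a+1})$. The relation on $u'$ is $P(u')=0$ in the word $(a+1,a)$, and $(u'-t_au)P(u')=0$ in the word $(a,a+1)$. For distant colors the two rings are equal. In each case the crossing commutes with both ring actions.

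These are the formulas of the polynomial representation of the quiver Hecke (KLR) algebra \cite{KL,Rou} with parameters $Q_{a,a+1}(u,u')=t_au-u'$. Thus we have an action of this algebra over $\A$, with its usual grading. The bimodule $F_a^{(k)}$ is the ring of $S_k$-invariants in $F_a^k$, so up to shift it is the image of a primitive nilHecke idempotent.

\section{Bigons and circles}\label{sec:comp}

\begin{defn}
For $1\le i<\ell$, let $\La_i^k$ be the $F$-word from $\mu$ to $\mu$ which applies each $F_a^{(k)}$ once, in the order
\[ i,\ i+1,\ \dots,\ \ell-1,\quad i-1,\ i-2,\ \dots,\ 1,\quad \ell . \]
Write $V_i=\La_i^1$, and let $U_a$ be the alphabet moved by the step of color $a$.
\end{defn}

These will be the exterior powers for the factor $GL_{m_i}$. If $k>m_i$, the first step is zero or lands on a bad object, so $\La_i^k=0$ in $\J$. Note that color $a$ precedes color $a+1$ exactly when $a$ lies in $C=\{i,\dots,\ell-1\}$.

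\subsection{The bigon}

Denote the alphabets of the two factors of $\La_i^k\ot\La_i^l$ by $U'_a$ and $U''_a$. Define a \emph{merge} $M_{k,l}\colon\La_i^k\ot\La_i^l\to\La_i^{k+l}$ and a \emph{split} $S_{k,l}$ in the other direction by
\begin{align*}
M_{k,l}(f)&=\sum f\cdot\frac{\prod_{a\in C}\Res(t_aU'_a,U''_{a+1})}{\prod_a\Res(U'_a,U''_a)},&
S_{k,l}(f)&=f\cdot\prod_{a\notin C}\Res(t_aU''_a,U'_{a+1}).
\end{align*}
The sum is over all splittings $U_a=U'_a\sqcup U''_a$ with $|U'_a|=k$, one for each color.

These are bimodule maps. Indeed, the merge uses crossings to bring the two steps of each color together, and then applies the Frobenius trace for $S_k\times S_l\subset S_{k+l}$. The split uses the inclusion of rings, followed by crossings. Both have degree zero, since $1\in\La_i^k$ has degree $ik^2-kn$. Resultants are multiplicative in each alphabet, so merges are associative and splits are coassociative.

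\begin{claim}\label{cl:bigon}
One has $M_{k,l}S_{k,l}=(-1)^{ikl}q^{kl}\qb{k+l}{k}$.
\end{claim}

\begin{proof}
The composite is multiplication by $M_{k,l}S_{k,l}(1)$. Computed in the polynomial ring on the alphabets $U_a$, this has degree zero, so it is a constant. To evaluate it, set every $U_a$ equal to one alphabet $U$. A term then vanishes unless all the $U'_a$ agree. What remains is
\[ (-1)^{ikl}\sum_{U=U'\sqcup U''}\frac{\Res(zU'',U')}{\Res(U'',U')}. \]
Let the ratios of successive variables in $U$ tend to infinity. Each term tends to $z^N$, where $N$ counts the pairs $u''\gg u'$. The sum of these powers is $q^{kl}\qb{k+l}{k}$.
\end{proof}

Thus $\La_i^k$ is a summand of $V_i^{\ot k}$ over $K$. Let $\pi_k$ be the corresponding idempotent, a multiple of the iterated merge followed by the iterated split.

\subsection{Traces}

Let $Q$ be the fraction field of $R$, and let $B$ be an $F$-word from $\nu$ to $\nu'$. Then $B\ot_{R_\nu}Q$ is a product of copies of $Q$, one for each way of choosing the variables to be moved. Such a choice fills the blocks of $\nu'$ with values $y_r=z^{c_r}x_{\sigma(r)}$. Put
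\[ \theta=\operatorname{sgn}(\sigma)\,\frac{\Delta_{\nu'}(y)}{\Delta_\nu(x)}, \]
where $\Delta_\nu$ is the product of the Vandermonde determinants of the blocks. This does not depend on the ordering within the blocks. It depends only on the homomorphism $R_{\nu'}\to Q$, so multiplication by $\theta$ commutes with all bimodule maps. Hence
\[ \tr(f)=\operatorname{Tr}_Q(\theta f),\qquad f\in\End(B), \]
satisfies $\tr(fg)=\tr(gf)$ for maps between any two $F$-words.

The weight $\theta$ is multiplicative along a word. A step $F_a^{(k)}$, applied when blocks $a$ and $a+1$ are $A$ and $A'$, contributes
\begin{equation}\label{eq:theta}
(-1)^{k(|A|-k)}\,\frac{\Res(t_aU,A')}{\Res(U,A\setminus U)},
\end{equation}
with an extra factor $(-1)^{k(n-k)}z^{\binom k2}$ when $a=\ell$.

\begin{claim}\label{cl:trace}
Work over $K$, and let $X,Y$ be $F$-words from $\mu$ to $\mu$. For each $f\in\End^0(X\ot Y)$ there is $f'\in\End^0(Y)$ such that
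\[ \tr\big((f\ot1_Z)(1_X\ot g)\big)=\tr\big((f'\ot 1_Z)\,g\big) \]
for all such words $Z$ and all $g\in\End(Y\ot Z)$. Moreover, $\tr$ descends to a $K$-valued trace on degree zero endomorphisms of $F$-words in $\J_K$, and it is multiplicative under $\ot$.
\end{claim}

\begin{proof}
We close off the leftmost factor $F=F_a^{(k)}$. Its underlying ring is a Frobenius extension of both the source ring and the target ring. The coproduct over the target gives a map $1\to EF$. Multiplication, followed by the trace to the source, gives a map $EF\to1$.

After localization the coproduct is supported on the diagonal, where its value is $\Res(t_aU,A')$. The trace to the source divides by $\Res(U,A\setminus U)$ and sums over $U$. So, up to a constant, conjugating $1_E\ot f$ by these two maps is the partial trace over $U$ with weights \eqref{eq:theta}.

Repeating this for each factor of $X$ produces $f'$. It has degree zero because the total weight along $X$ has degree zero. The operation preserves $\I$. When $Y$ is empty it shows that $\tr(f)$ is a scalar endomorphism of the unit, and this scalar must vanish if $f\in\I$. Multiplicativity also follows from the case of empty $Y$.
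\end{proof}

The \emph{dimension} of a summand of an $F$-word is the trace of its idempotent.

\subsection{The circle}

\begin{claim}\label{cl:circle}
One has $\dim\La_i^k=\epsilon_i^k\qb{m_i}{k}$, where $\epsilon_i=(-1)^{i+1}q^{\mu_i+\mu_{i+1}-1}$.
\end{claim}

\begin{proof}
We may assume $k\le m_i$. For weakly decreasing $\gamma\in\Z^k$, define $s_\gamma=\det(h_{\gamma_r-r+s})$, where the $h_j$ are complete symmetric functions. This vanishes if $\gamma_k<0$. Adding an integer to $\gamma$ means adding it to every entry. We use the classical identity
\begin{equation}\label{eq:push}
\sum_{U\subset A,\ |U|=k}s_\lambda(U)\frac{\Res(U,A')}{\Res(U,A\setminus U)}=s_{\lambda+(|A'|-|A|+k)}(A-A').
\end{equation}
For $k=1$ this is the residue theorem, and the Cauchy--Binet formula gives the general case.

We close off the steps of $\La_i^k$ from last to first. The answer is a scalar, so we may work modulo the positive degree part of $R_\mu$. This removes the original blocks $X_a$ from the right side of \eqref{eq:push}.

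For color $\ell$, the two blocks are $X_\ell+U_{\ell-1}$ and $X_1-U_1$. Put $N=\mu_1-\mu_\ell$. Apart from signs, this step gives $z^{\binom k2+k(\mu_1-k)}$ times
\[ s_{(N-k)^k}(U_{\ell-1}+z^{-1}U_1)=\sum_\lambda z^{-|\lambda|}\,s_\lambda(U_1)\,s_{\lambda^c}(U_{\ell-1}), \]
where $\lambda$ and $\lambda^c$ are complementary in a $k\times(N-k)$ box.

By \eqref{eq:push}, a color $a<i$ sends $s_\gamma(U_a)$ to $s_{\gamma-m_a}(U_{a+1})$. A color $i<a<\ell$ sends $s_\gamma(U_a)$ to $s_{\gamma-m_a}(U_{a-1})$. After all these steps the sum has become
\[ z^{-k(\mu_1-\mu_i)}\sum_\lambda z^{-|\lambda|}\,s_\lambda(U_i)\,s_{\lambda^c}(U_i), \]
with complements now taken in a $k\times(m_i-k)$ box. Color $i$ extracts the coefficient of $s_{(m_i-k)^k}$, which is $1$ in each product. Finally $\sum_\lambda z^{-|\lambda|}=q^{-k(m_i-k)}\qb{m_i}{k}$.

The total exponent of $q$ is
\[ k(k-1)+2k(\mu_i-k)-k(m_i-k)=k(\mu_i+\mu_{i+1}-1). \]
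The signs in \eqref{eq:theta} multiply to $(-1)^{k(n-ik)+k(n-k)}=(-1)^{k(i+1)}$.
\end{proof}

\section{The generic equivalence}\label{sec:generic}

\subsection{Arguments from categorification}

Let $\mathbf f$ be Lusztig's $\Z[v^{\pm1}]$-form of half of quantum affine $\mathfrak{sl}_\ell$, generated by divided powers $F_a^{(k)}$. The variable $v$ records the grading, and is unrelated to $q$. Let $\mathbf f_\delta$ be the sum of the weight spaces of weights $d\delta$, $d\ge0$. Let $\mathbf n\subset\mathbf f_\delta$ be the ideal spanned by the words in \eqref{eq:bad}. We quote three results.

\begin{enumerate}
\item[(a)] \cite{BCP}, \cite[Theorem 3.13]{BN}. The algebra $\mathbf f_\delta$ contains a copy of the ring of symmetric functions in $\ell-1$ alphabets. For each $(\ell-1)$-tuple of partitions $\bl$ there is a canonical basis element $b_\bl$ congruent to the Schur function $s_\bl$ modulo $\mathbf n$. These elements are distinct, and all other canonical basis elements of $\mathbf f_\delta$ lie in $\mathbf n$.
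\item[(b)] \cite{SV}, see also \cite{McG}. The map $x\mapsto x1_\mu$ from $\mathbf f$ to the affine Schur algebra sends canonical basis elements to Kazhdan--Lusztig basis elements or to zero. The nonzero images are distinct.
\item[(c)] \cite{KL,Rou}. Over any field and for any parameters, the split Grothendieck ring of graded projective KLR modules is $\mathbf f$.
\end{enumerate}

Statement (a) is the unitriangularity of the canonical basis against the PBW basis. A PBW element of weight $d\delta$ which involves real root vectors begins with root vectors on which $h$ is negative, so it lies in $\mathbf n$.

\begin{lemma}\label{lem:local}
Let $\hat\A$ be the completion of $\A$ at a maximal ideal. Suppose two sums of shifted $F$-words from $\mu$ to $\mu$ have the same class in $\mathbf f_\delta/\mathbf n$. Then they are isomorphic in $\J\ot\hat\A$, through maps coming from the KLR algebra.
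\end{lemma}

\begin{proof}
After adding words as in \eqref{eq:bad} to both sides, the classes agree in $\mathbf f$. By (c), the corresponding projective modules are isomorphic over the residue field. The isomorphism lifts to $\hat\A$, and the added words vanish in $\J$.
\end{proof}

By (a), (b) and Proposition \ref{prop:soergel}, each $b_\bl$ gives an object $L_\bl$ of $\J_K$ which is simple or zero. The nonzero ones are pairwise non-isomorphic, and the $L_\bl$ multiply by the Littlewood--Richardson rule.

\begin{claim}\label{cl:ek}
After renumbering the alphabets and transposing partitions in some of them, the class of $\La_i^k$ in $\mathbf f_\delta/\mathbf n$ is the elementary symmetric function $e_k$ in alphabet $i$.
\end{claim}

\begin{proof}
A monomial in divided powers with no repeated color is a canonical basis element. Indeed, for a suitable orientation it is the class of the constant sheaf on the space of quiver representations \cite[Part II]{LusBook}.

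The claim does not involve $\mu$, so we may test it with all $m_i$ large. Then $\La_i^k\neq0$ by Claim \ref{cl:circle}, so its class is some $b_\bl$. The monomials $V_1,\dots,V_{\ell-1}$ are distinct in $\mathbf f$, since in weight $\delta$ the only relations commute distant colors. We number the alphabets accordingly. Since $\La_i^2$ is a summand of $V_i^{\ot2}$, we can make it correspond to $(1,1)$ by transposing if necessary.

Now fix $i$ and drop it from the notation. Write $d_k=\dim\La^k$, and let $p_j$ be $\pi_2$ acting on factors $j,j+1$ of $V^{\ot k}$. Since $V$ is simple, the partial trace of $\pi_2$ is a scalar, necessarily $d_2/d_1$. Hence
\[ \tr\big(p_1(1\ot\pi_{k-1})\big)=d_{k-1}d_2/d_1. \]
As $d_2\ne d_1^2$, we conclude that
\begin{equation}\label{eq:notall}
p_1(1\ot\pi_{k-1})\ne 1\ot\pi_{k-1}\qquad\text{whenever } k\ge2 \text{ and }\La^{k-1}\ne0.
\end{equation}
This holds for every $\mu$.

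Let $k\ge3$. By induction $V\ot\La^{k-1}=L_{(1^k)}\oplus L_{(2,1^{k-2})}$, and $\La^k$ is one of the two summands. View both inside $V^{\ot k}$. Coassociativity shows that $p_1$ is the identity on $\La^k$. It is also the identity on $L_{(1^k)}$, since $(1^k)$ has multiplicity one in both $V^{\ot k}$ and $\La^2\ot V^{\ot(k-2)}$. By \eqref{eq:notall}, we must have $\La^k=L_{(1^k)}$.
\end{proof}

Return to arbitrary $\mu$. If some component $\lambda^{(i)}$ has more than $m_i$ rows, then $L_\bl=0$ by the dual Jacobi--Trudi formula. Otherwise the same formula and Claim \ref{cl:circle} express $\dim L_\bl$ as a unit times a product of quantum dimensions, so $L_\bl\neq 0$.

\subsection{The Hecke relation}

\begin{claim}\label{cl:hecke}
On $V_i^{\ot3}$ in $\J_K$ one has $p_1p_2p_1-[2]^{-2}p_1=p_2p_1p_2-[2]^{-2}p_2$.
\end{claim}

\begin{proof}
We may assume $m=m_i\ge2$. Both $p_1$ and $p_2$ act by $1$ on $L_{(1,1,1)}$ and by $0$ on $L_{(3)}$. On the two-dimensional multiplicity space of $L_{(2,1)}$ they are idempotents of rank one. Let $c$ be the ordinary trace of their product there. Then the relation holds with $c$ in place of $[2]^{-2}$. Computing $\tr(p_1p_2)$ in two ways gives
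\[ d_2^2/d_1=d_3+c\,(d_1d_2-d_3). \]
By Claim \ref{cl:circle} this simplifies to $[m+1]/[2]=c\,[2][m+1]$.
\end{proof}

This is the relation satisfied by the projections onto the exterior square for $U_q(\gl_m)$. Together with $p_j^2=p_j$ and the commutation of distant generators, it presents the Hecke algebra.

\subsection{Crossings between different factors}

For $i\ne j$, let $c_{ij}\colon V_i\ot V_j\to V_j\ot V_i$ be the KLR diagram which crosses one word past the other. It has degree zero, since $\delta$ is isotropic.

\begin{lemma}\label{lem:mackey}
Consider $V_{i_1}\ot\dots\ot V_{i_r}$ with distinct indices, and any reordering of it. The image in $\J$ of the degree zero KLR maps between them is spanned over $\A$ by the diagram which permutes the factors. The image of this diagram does not depend on a choice of reduced expression.
\end{lemma}

\begin{proof}
The KLR maps have a basis of diagrams $\psi_w$ multiplied by dots, where we may choose any reduced expression for each permutation $w$ of the strands. Number the tensor factors in the order they are applied, and fix $s,t$. Let $D$ be the set of strands which start in the first $s$ factors \emph{and} end in the first $t$ factors. Define $D'$ likewise, with \emph{or}. The weights of $D$ and $D'$ sum to $(s+t)\delta$, so $h(D)+h(D')=0$.

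A strand which precedes a strand of $D$ at both ends is itself in $D$. So $w$ has a reduced expression which first moves $D$ to the beginning of the word. The same holds for $D'$. By \eqref{eq:bad}, we can choose $\psi_w$ to vanish in $\J$ unless $h(D)=0$ for all $s,t$.

In the remaining case every $D$ has weight in $\Z\delta$, so $w$ carries each factor onto a factor. Crossings between different factors contribute total degree zero. A crossing within a factor has degree $1$ if the colors are adjacent, and degree $0$ otherwise. For $i\ne j$, the words $V_i$ and $V_j$ order some pair of adjacent colors differently. So in degree zero there are no dots, and each $V_i$ is carried identically to $V_i$.

Finally, two reduced expressions for this permutation differ by basis elements with fewer crossings, and these vanish.
\end{proof}

In particular, the $c_{ij}$ satisfy the braid relation on three distinct indices. Also, when $V_i$ and $V_j$ are nonzero, $c_{ji}c_{ij}$ is a scalar in $\A$. The ring $\mathbf f_\delta/\mathbf n$ is commutative by (a). Hence Lemmas \ref{lem:local} and \ref{lem:mackey} show that this scalar is a unit in every completion $\hat\A$. Therefore $c_{ij}$ is invertible in $\J$.

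\subsection{The functor}

\begin{prop}\label{prop:generic}
There is a monoidal functor $\Phi$ from polynomial representations of $\bigotimes_i U_q(\gl_{m_i})$ over $K$ to $\J_K$, fully faithful onto degree zero maps. It sends exterior powers to the $\La_i^k$. For $i<j$, it sends the flip of vector representations to $c_{ij}$.
\end{prop}

\begin{proof}
For each $i$ with $m_i>0$, take the monoidal category whose endomorphism algebras are the finite Hecke algebras. Let $\mathcal H$ be the tensor product of these categories. It is generated by the idempotents $p$ and by invertible flips for $i<j$. The relations are the Hecke relation, the braid relation for three distinct indices, and the compatibility of flips with $p$.

We have checked the first two relations in $\J_K$. The third is automatic. The object $V_i\ot V_i\ot V_j$ is multiplicity free, so an idempotent on it is determined by the isomorphism class of its image. We obtain a monoidal functor $\mathcal H\to\J_K$.

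The antisymmetrizer goes to the largest summand of $V_i^{\ot k}$ on which every $p_j$ is the identity. This contains $\La_i^k$. By induction it lies in $V_i\ot\La_i^{k-1}=\La_i^k\oplus L_{(2,1^{k-2})}$, so it equals $\La_i^k$ by \eqref{eq:notall}. By the dual Jacobi--Trudi formula, the Young idempotent of shape $\bl$ goes to $L_\bl$.

Thus the functor kills exactly those Young idempotents which are killed by quantum Schur--Weyl duality, and sends the others to distinct simple objects. The Karoubi envelope of $\mathcal H$ is semisimple, so the proposition follows.
\end{proof}

\section{The integral equivalence}\label{sec:integral}

\subsection{Webs}

Let $\Fund\subset\Tilt_q(G_\mu)$ be the full subcategory of tensor products of exterior powers. We recall some standard facts \cite{Don,CKM,ELL,Bru}. Its morphism spaces are free over $\A$ and commute with base change. They are generated by the flips between different factors of $G_\mu$, together with merges and splits within each factor. Merges are associative and surjective. A split followed by a merge is a unit times a quantum binomial coefficient. Over a field, the summands of sums of these objects are the polynomial tilting modules.

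Let $\varpi\in\A$ be a prime element, and let $\OO=\A_{(\varpi)}$. The next lemma uses the familiar splitting property of the Steinberg module; compare \cite{Cou}.

\begin{lemma}\label{lem:split}
Work in $\Fund\ot\OO$.
\begin{enumerate}
\item If $f$ is nonzero modulo $\varpi$, there are $P$ and $g$ such that $g\circ(1_P\ot f)$ is an endomorphism which is not nilpotent modulo $\varpi$. The same holds with $P$ on the right. If $f$ involves only one factor of $G_\mu$, so may $P$ and $g$.
\item If $f$ is an endomorphism and $\Phi(f)/\varpi$ lies in $\J\ot\OO$, then $f$ is nilpotent modulo $\varpi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The residue field is either $\mathbb F_p(q)$ or a number field. Over it there is a nonzero polynomial tilting module $P_0$ which is both projective and injective. One takes the trivial module if $q$ is not a root of unity, and the Steinberg module otherwise \cite{APW,And}.

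The image of $1_{P_0}\ot f$ is $P_0\ot\operatorname{im}f$, which is nonzero, projective and injective. So some $g\circ(1_{P_0}\ot f)$ is a nonzero idempotent. Realize $P_0$ as a summand of an object $P$ of $\Fund$, extend $g$ by zero, and lift it to $\OO$. This proves (1).

In (2), the element $\Phi(f)/\varpi$ lies in a finite $\OO$-algebra, so it is integral over $\OO$. Since $\Phi$ is faithful, $f$ satisfies a monic polynomial whose other coefficients are divisible by $\varpi$.
\end{proof}

\subsection{Comparing lattices}

Identify the image under $\Phi$ of each exterior power with $\La_i^k$, in the unique way which matches the iterated merges out of $V_i^{\ot k}$.

\begin{prop}\label{prop:lattice}
The functor $\Phi$ identifies the morphism spaces of $\Fund$ with the corresponding degree zero morphism spaces of $\J$.
\end{prop}

\begin{proof}
First we show that the generators land in $\J$. By associativity, merges go to the $M_{k,l}$. For $k+l\le m_i$, the space $\Hom^0(\La_i^{k+l},\La_i^k\ot\La_i^l)$ is one-dimensional over $K$. So splits go to multiples of the $S_{k,l}$, and by Claim \ref{cl:bigon} the multiples are units of $\A$. Flips of vector representations go to $c_{ij}^{\pm1}$, which lie in $\J$.

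For a general flip, let $X=\La_i^k\ot\La_j^l$ and $X'=\La_j^l\ot\La_i^k$, assumed nonzero. These are simple over $K$. Their degree zero endomorphism rings are finite extensions of $\A$ inside $K$, so they equal $\A$. By Lemma \ref{lem:local}, $X$ and $X'$ are isomorphic over each $\hat\A$. Hence $\Hom^0(X,X')$ is locally free of rank one. It is therefore free, and a generator $\gamma$ is an isomorphism.

The flip goes to $a\gamma$ for some $a\in K$. Let $M\ot M'\colon V_i^{\ot k}\ot V_j^{\ot l}\to X$ be the product of the iterated merges. By naturality, $a\gamma\circ(M\ot M')$ is a composite of merges and maps $c_{ij}^{\pm1}$. So $a(M\ot M')$ lies in $\J$.

Suppose that $a$ has a pole at $\varpi$. Then $M\ot M'$ is divisible by $\varpi$ in $\J\ot\OO$. Apply Lemma \ref{lem:split}(1) to each merge within its own factor, tensoring on the left for the first and on the right for the second. The tensor product of the two resulting endomorphisms is not nilpotent modulo $\varpi$. Its image under $\Phi$ is divisible by $\varpi$, which contradicts Lemma \ref{lem:split}(2). Thus $a\in\A$.

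So $\Phi$ gives an inclusion $H\subset H'$ of lattices in one $K$-vector space, where $H$ is a morphism space of $\Fund$. If $H\ot\OO\ne H'\ot\OO$, then some $f\in H\ot\OO$ is nonzero modulo $\varpi$ while $\Phi(f)$ is divisible by $\varpi$. The two parts of Lemma \ref{lem:split} again contradict each other. Therefore $H'\subset\bigcap_\varpi H_{(\varpi)}$, and this intersection is $H$ because $H$ is free.
\end{proof}

Let $\Tilt^+$ be the additive Karoubi envelope of $\Fund$. Let $\J^+\subset\J$ be generated by the $F$-words under sums, shifts and summands.

\begin{cor}\label{cor:plus}
The functor $\Phi\colon\Tilt^+\to\J^+$ is a degree-zero equivalence.
\end{cor}

\begin{proof}
There are no maps of negative degree, since this is true over $K$ and morphism spaces are torsion-free.

Let $B$ be an $F$-word from $\mu$ to $\mu$. By (a) and Claim \ref{cl:ek}, its class in $\mathbf f_\delta/\mathbf n$ is a polynomial in the classes of the $\La_i^k$, with coefficients in $\Z[v^{\pm1}]$. By Lemma \ref{lem:local}, over each $\hat\A$ the object $B$ is a summand of a sum of shifted products of the $\La_i^k$.

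The maps factoring through such sums form an ideal of $\End^0(B)$. This ideal is everything after each completion, so it is everything. Thus $B$ is a summand of such a sum over $\A$. An idempotent on that sum is triangular with respect to the shifts, so it is conjugate to its diagonal part. Proposition \ref{prop:lattice} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:end}

Assume $\ell\ge n+2$. Let $\Omega$ be the invertible bimodule $R_\nu$ whose left action is twisted by $x_j\mapsto zx_j$. It commutes up to isomorphism with every $1$-morphism, by rescaling each graded piece.

\begin{claim}\label{cl:omega}
The bimodule $\Omega$ is an $F$-word, and $\Omega^{-1}$ lies in $\SB$. Up to shift, each $E_a^{(k)}$ is a power of $\Omega^{-1}$ times an $F$-word.
\end{claim}

\begin{proof}
If block $a+1$ is empty, call $F_a^{(\nu_a)}$ a \emph{slide}. It is invertible, with inverse $E_a^{(\nu_a)}$. Follow it by slides of colors $a-1,a-2,\dots$, continuing cyclically. After $\ell(\ell-1)$ slides every variable has gone around once, so the product is $\Omega$. This proves the first statement, and the second for inverse slides.

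Now take any $E_a^{(k)}$ with $k\ge1$. Some block other than $a$ and $a+1$ is empty. Conjugating by slides which do not touch these two blocks, we may assume that block $a+2$ is empty. Then $E_a^{(k)}$ is obtained by applying $F_{a+1}^{(\nu_{a+1}-k)}$, then $F_a^{(\nu_a)}$, then two inverse slides.
\end{proof}

Hence every object of $\J$ lies in $\Omega^{-N}\ot\J^+$ for some $N$. All powers of $\Omega$ are simple over $K$. By Corollary \ref{cor:plus}, $\Omega=\Phi(D)$ for a module $D=\bigotimes_i\det_i^{a_i}$ of rank one.

We claim that $a_i>0$ whenever $m_i>0$. Let $V_i^*$ be the adjoint word to $V_i$. Since $\dim V_i\ne0$, the maps in the proof of Claim \ref{cl:trace} exhibit the unit as a summand of $V_i^*\ot V_i$ over $K$. Tensor with a large power of $\Omega$. We find that $D^{\ot N}$ is a summand of the product of a polynomial representation with the $i$-th vector representation. This forces $a_i>0$.

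So every object of $\Tilt_q(G_\mu)$ lies in $D^{\ot(-N)}\ot\Tilt^+$ for some $N$. Let $\J^0$ be the monoidal category of objects $\Omega^{-N}\ot\Phi(T)$, $T\in\Tilt^+$, with degree zero maps. Every object of $\J$ is a sum of shifts of objects of $\J^0$, and there are no maps of negative degree between objects of $\J^0$.

It remains to extend $\Phi$ to a monoidal equivalence $\Tilt_q(G_\mu)\to\J^0$. Both sides are recovered from the pair $(\Tilt^+,D)$ in the same way. As a right module category over $\Tilt^+$, each is the colimit of
\[ \Tilt^+\xrightarrow{\,D\ot-\,}\Tilt^+\xrightarrow{\,D\ot-\,}\cdots . \]
As a monoidal category, each is the category of module endofunctors of this colimit. Indeed, such an endofunctor $\Psi$ satisfies
\[ \Psi(X)\ot D^{\ot N}\cong\Psi(X\ot D^{\ot N})\cong\Psi(1)\ot X\ot D^{\ot N} \]
for large $N$, so it is canonically $\Psi(1)\ot-$. This proves Theorem \ref{thm:main}. \qed

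\appendix
\section{Soergel's conjecture for generic $q$}

We prove Proposition \ref{prop:soergel}. We may assume $n\ge2$.

Rotation of the Dynkin diagram gives an invertible bimodule. There are no maps between bimodules involving different powers of it, as one sees by comparing the left and right actions of $x_1\cdots x_n$. So it suffices to treat the affine Coxeter group. It acts faithfully on $K^n$ by monomial matrices whose nonzero entries have product $1$. Such a matrix fixes a hyperplane exactly when it is one of the affine reflections or the identity, so the representation is reflection faithful.

The Soergel--Williamson classification and Hom formula \cite{Wil} therefore apply; see \cite{ET} for the adjustments needed because the realization is unbalanced. By \cite{Wil}, the proposition follows once ordinary indecomposable Soergel bimodules are known to have Kazhdan--Lusztig characters. These characters do not change when we extend the field or add a trivial summand to the realization.

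Let $\OO_1=\mathbb R[[q-1]]$. Take the free $\OO_1$-module on the simple roots and one further vector $\omega$. Let the coroots act on the roots by the exotic Cartan matrix, and let the $j$-th coroot take the value $\delta_{j0}$ on $\omega$. At $q=1$ this is the usual Kac--Moody realization, for which Soergel's conjecture holds \cite{EW}. Over the fraction field the Cartan matrix is invertible, so this realization is ours plus a trivial summand.

By Libedinsky \cite{Lib}, the maps between Bott--Samelson bimodules at $q=1$ are generated by polynomials and by maps involving only one finite parabolic subgroup of rank at most two. Representations of finite groups do not deform in characteristic zero, so all these generators lift to $\OO_1$. Reduction modulo $q-1$ is therefore surjective on morphism spaces. Its kernel consists of the multiples of $q-1$, because the bimodules are free over $\OO_1$.

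Now lift idempotents. Over $\OO_1$, each Bott--Samelson bimodule decomposes with the same multiplicities as at $q=1$. The morphism spaces between the summands are free, with the same graded ranks as at $q=1$. So the summands remain indecomposable and distinct over the fraction field. By triangularity, their characters are the Kazhdan--Lusztig basis elements. \qed

\begin{thebibliography}{99}
\bibitem{And} H. H. Andersen, \emph{The strong linkage principle for quantum groups at roots of 1}, J. Algebra 260 (2003).
\bibitem{APW} H. H. Andersen, P. Polo, K. Wen, \emph{Representations of quantum algebras}, Invent. Math. 104 (1991).
\bibitem{BCP} J. Beck, V. Chari, A. Pressley, \emph{An algebraic characterization of the affine canonical basis}, Duke Math. J. 99 (1999).
\bibitem{BN} J. Beck, H. Nakajima, \emph{Crystal bases and two-sided cells of quantum affine algebras}, Duke Math. J. 123 (2004).
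\bibitem{Bez} R. Bezrukavnikov, \emph{On tensor categories attached to cells in affine Weyl groups}, Adv. Stud. Pure Math. 40 (2004).
\bibitem{BO} R. Bezrukavnikov, V. Ostrik, \emph{On tensor categories attached to cells in affine Weyl groups II}, Adv. Stud. Pure Math. 40 (2004).
\bibitem{Bru} J. Brundan, \emph{The $q$-Schur category and polynomial tilting modules for quantum $GL_n$}, Pacific J. Math. 336 (2025).
\bibitem{CKM} S. Cautis, J. Kamnitzer, S. Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).
\bibitem{Cou} K. Coulembier, \emph{Monoidal abelian envelopes}, Compos. Math. 157 (2021).
\bibitem{Don} S. Donkin, \emph{The $q$-Schur algebra}, LMS Lecture Note Series 253, 1998.
\bibitem{EQS} B. Elias, \emph{Quantum Satake in type $A$: part I}, arXiv:1403.5570.
\bibitem{ELL} B. Elias, \emph{Light ladders and clasp conjectures}, arXiv:1510.06840.
\bibitem{ET} B. Elias, K. P. Thomas, \emph{Quantum Satake in type $A$: the general and generic case}, arXiv:2609.23253.
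\bibitem{EW} B. Elias, G. Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. 180 (2014).
\bibitem{KW} D. Kazhdan, H. Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. 16 (1993).
\bibitem{KL} M. Khovanov, A. Lauda, \emph{A diagrammatic approach to categorification of quantum groups I--III}, Represent. Theory 13 (2009); Trans. Amer. Math. Soc. 363 (2011); Quantum Topol. 1 (2010).
\bibitem{KM} A. Kleshchev, R. Muth, \emph{Imaginary Schur--Weyl duality}, arXiv:1312.6104.
\bibitem{Lib} N. Libedinsky, \emph{Sur la cat\'egorie des bimodules de Soergel}, J. Algebra 320 (2008).
\bibitem{LusA} G. Lusztig, \emph{The two-sided cells of the affine Weyl group of type $\tilde A_n$}, MSRI Publ. 4 (1985).
\bibitem{LusIV} G. Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).
\bibitem{LusBook} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
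\bibitem{LusTensor} G. Lusztig, \emph{Cells in affine Weyl groups and tensor categories}, Adv. Math. 129 (1997).
\bibitem{MT} M. Mackaay, A.-L. Thiel, \emph{Categorifications of the extended affine Hecke algebra and the affine $q$-Schur algebra $S(n,r)$ for $2<r<n$}, arXiv:1302.3102.
\bibitem{McGcells} K. McGerty, \emph{Cells in quantum affine $\mathfrak{sl}_n$}, arXiv:math/0209055.
\bibitem{McG} K. McGerty, \emph{On the geometric realization of the inner product and canonical basis for quantum affine $\mathfrak{sl}_n$}, arXiv:1009.5411.
\bibitem{Mur} H. Murata, \emph{Quantum imaginary Schur--Weyl duality}, arXiv:2607.01026.
\bibitem{Rou} R. Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.
\bibitem{SV} O. Schiffmann, E. Vasserot, \emph{Geometric construction of the global base of the quantum modified algebra of $\widehat{\gl}_N$}, arXiv:math/9903018.
\bibitem{Shi} J.-Y. Shi, \emph{The Kazhdan--Lusztig cells in certain affine Weyl groups}, Lecture Notes in Math. 1179, 1986.
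\bibitem{ShiOrder} J.-Y. Shi, \emph{The partial order on two-sided cells of certain affine Weyl groups}, J. Algebra 179 (1996).
\bibitem{Wil} G. Williamson, \emph{Singular Soergel bimodules}, arXiv:1010.1283.
\bibitem{Xi} N. Xi, \emph{The based ring of two-sided cells of affine Weyl groups of type $\tilde A_{n-1}$}, Mem. Amer. Math. Soc. 157 (2002).
\end{thebibliography}

\end{document}
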